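\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bn}{{\boldsymbol{\nu}}}
\newcommand{\spin}{\mathrm{spin}}
\newcommand{\pr}{\operatorname{pr}}

\title{Non-vanishing of Spinor L-functions Attached to Siegel Modular Forms of Degree Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
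We study central values of the degree 8 spinor $L$-functions attached to vector-valued Siegel cusp forms for $\mathrm{Sp}_6(\bZ)$. Without assuming any Riemann Hypothesis, we show that for all but an arbitrarily small proportion of weights, a positive harmonic proportion of these values are non-zero. The proof uses a Petersson formula and a sharp large sieve inequality for Whittaker coefficients, together with a mollifier that needs no second moment beyond the square root of the conductor. Under GRH we also show that the weighted low-lying zeros have symplectic symmetry, for Fourier support in $(-\frac34,\frac34)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Since the work of H. L. Montgomery \cite{Mo} on pair correlation, zeros of $L$-functions have been modelled by eigenvalues of random matrices. N. Katz and P. Sarnak \cite{KS} conjectured that the zeros near the central point in a family are governed by a classical group attached to that family. For a symplectic family the predicted density is
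\[
W(Sp)(x)=1-\frac{\sin 2\pi x}{2\pi x},
\]
and almost all central values should be non-zero. J. P. Keating and N. C. Snaith \cite{KeS} further predicted that their typical size is $(\log c)^{1/2+o(1)}$, where $c$ is the conductor.

There are two standard ways to obtain a positive proportion of non-vanishing. One assumes the Generalized Riemann Hypothesis (GRH) and computes the density of low-lying zeros, as in \cite{ILS}. The other is unconditional and uses mollified moments, as in \cite{So}. It normally requires mean squares of Dirichlet polynomials of length $c^{1/2+\delta}$.

For Siegel modular forms of degree 2, E. Kowalski, A. Saha and J. Tsimerman \cite{KST} found that the weighted low-lying zeros of spinor $L$-functions are symplectic. S. Zhao \cite{Zh} enlarged the support and deduced, on GRH, a weighted non-vanishing proportion of $3/4$. V. Blomer \cite{Bl} computed two moments and obtained the proportion $\gg1/\log k$ unconditionally. For standard $L$-functions see \cite{Zh,BD} in degree 2 and \cite{KWY} in general degree.

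In this article we treat spinor $L$-functions in degree 3. Their functional equation was proved by A. Pollack \cite{Po} under a condition on Fourier coefficients, and by G. Chenevier and W. T. Gan \cite{CG} in general. We know of no earlier positive proportion result for their central values, even under GRH.

A \emph{weight} is a triple of integers $k=(k_1\ge k_2\ge k_3\ge4)$ with even sum. Consider the holomorphic cusp forms for $\mathrm{Sp}_6(\bZ)$ with values in the representation of $\mathrm{GL}_3(\bC)$ of highest weight $k$. Let $H_k$ contain one form from each Hecke eigenspace. Each $F\in H_k$ has Satake parameters $\theta_p(F)\in\mathrm{Spin}_7(\bC)$ and a degree 8 Euler product
\[
L(s,F;\spin)=\prod_p\det\left(1-\spin(\theta_p(F))p^{-s}\right)^{-1}.
\]

Our harmonic weights come from Whittaker coefficients. Let $G=\mathrm{PGSp}_6$, defined by an anti-diagonal form, and let $N$ be its upper triangular unipotent subgroup. Put $G_\infty=\mathrm{Sp}_6(\bR)/\{\pm1\}$, $\Gamma=\mathrm{Sp}_6(\bZ)/\{\pm1\}$ and $\psi(n)=e(n_{12}+n_{23}+n_{34})$. For a function $u$ on $\Gamma\backslash G_\infty$ set
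\[
W_u(g)=\int_{N(\bZ)\backslash N(\bR)}u(ng)\overline{\psi(n)}\,dn,
\]
where the quotient has volume 1. Let $V_k\subset L^2(\Gamma\backslash G_\infty)$ be the sum of all discrete series subrepresentations with infinitesimal character
\[
\lambda=(k_1-1,k_2-2,k_3-3).
\]
This space is cuspidal \cite{Wa1} and has finite length. It is an orthogonal sum of Hecke eigenspaces $V_\pi$, indexed by a finite set $\cA_k$ of systems of eigenvalues. We regard $H_k$ as a subset of $\cA_k$. For $\pi\in\cA_k$ we define
\begin{equation}\label{omega}
\omega_\pi=\sup_{0\ne u\in V_\pi}\frac1{\|u\|^2}\int_{N(\bR)\backslash G_\infty}|W_u(g)|^2\,dg.
\end{equation}
In degree 1 this definition gives the Petersson weight $\Gamma(k-1)(4\pi)^{1-k}|a_f(1)|^2/\|f\|^2$. The conjecture of \cite{LM} expresses $\omega_\pi$ in terms of $L(1,\pi;\mathrm{Ad})^{-1}$, but we do not use this.

Throughout, $K$ is a large parameter and $\Omega$ is a compact subset of
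\[
\{x\in\bR^3: x_1>x_2>x_3>0,\ x_1\ne x_2+x_3\}.
\]
Implied constants may depend on $\Omega$. For $k\in K\Omega$ the analytic conductor of $L(s,F;\spin)$ is of size $K^8$, and we shall prove that
\begin{equation}\label{mass}
\sum_{F\in H_k}\omega_F=1+O\left((\log K)^{-2}\right).
\end{equation}

Our main result is as follows:

\begin{theorem}\label{main}
For every $\epsilon>0$ there is $c(\epsilon)>0$ with the following property. If $K$ is large enough, then all but at most $\epsilon K^3$ weights $k$ with $k_1\le K$ satisfy \eqref{mass} and
\begin{equation}\label{mainineq}
\sum_{\substack{F\in H_k\\ |L(1/2,F;\spin)|\ge(\log K)^{1/2-\epsilon}}}\omega_F\ \ge\ c(\epsilon).
\end{equation}
\end{theorem}

\begin{remark}
There are $(\frac1{12}+o(1))K^3$ weights with $k_1\le K$. The exponent $1/2$ is the one predicted in \cite{KeS}. We assume neither GRH nor the Ramanujan conjecture. In section \ref{s2} we quote results that rest on Arthur's classification \cite{Ar}, with the proviso on the twisted weighted fundamental lemma recorded in \cite[\S1]{CG}.
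\end{remark}

The proof also gives an unweighted count and a second moment bound of the conjectured order.

\begin{corollary}\label{count}
For $\epsilon>0$ and large $K$, all but at most $\epsilon K^3$ weights $k$ with $k_1\le K$ carry at least $K^{7/2-\epsilon}$ forms $F\in H_k$ with $L(1/2,F;\spin)\ne0$. Moreover,
\[
\sum_{k\in K\Omega}\sum_{F\in H_k}\omega_F|L(1/2,F;\spin)|^2\ll K^3(\log K)^3.
\]
\end{corollary}

On GRH we can treat every weight in $K\Omega$. For an even Schwartz function $\Phi$, let $D(F;\Phi)=\sum_\gamma\Phi(\frac{\gamma}{2\pi}\log K^8)$, summed over the non-trivial zeros $\frac12+i\gamma$ of $L(s,F;\spin)$.

\begin{theorem}\label{density}
Assume GRH for these spinor $L$-functions and for Rankin--Selberg $L$-functions of elliptic eigenforms of level one. Let $\hat\Phi$ be supported in $(-\frac34,\frac34)$. Then, uniformly for $k\in K\Omega$,
\[
\sum_{F\in H_k}\omega_FD(F;\Phi)=\hat\Phi(0)-\frac{\Phi(0)}2+o(1)=\int_{-\infty}^\infty\Phi(x)W(Sp)(x)\,dx+o(1).
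\]
\end{theorem}

\begin{corollary}\label{grh}
Under the same hypothesis, for every $k\in K\Omega$ the forms $F\in H_k$ with $L(1/2,F;\spin)\ne0$ have total harmonic weight at least $\frac7{12}-o(1)$.
\end{corollary}

\begin{remark}
Our large sieve is sharp only up to length $K^4$, which leaves no room for a mollifier. We therefore split the approximate functional equation according to the distance from $K^4$. Each piece is paired in $L^2$ with the part of the mollifier that fits, and the rest of the mollifier is estimated in $L^4$. The resulting loss is summable because of a factor $\zeta(2s)$ in the $L$-function.
\end{remark}

\begin{remark}
Several ingredients have precedents. Kloosterman terms are eliminated by the size or divisibility of their moduli in \cite{Bl2,Ja,Ma}. Localized vectors are used as in the orbit method of \cite{NV}. Mollifiers built from blocks of primes go back to \cite{RS}; see also \cite{Ha}. The terms closest to the square root of the conductor are handled by a sharp large sieve in \cite{Li}.
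\end{remark}

In section \ref{s2} we collect facts about the $L$-functions and their coefficients. In section \ref{s3} we prove the Petersson formula, the large sieve inequality and \eqref{mass}. The theorems are proved in section \ref{s4}. Section \ref{s5} contains the proofs of the corollaries and describes the limits of the method.

\section{Spinor and Standard L-functions}\label{s2}

From now on $k\in K\Omega$.

\subsection{The Spinor L-function}
Let $w_1,\dots,w_4$ be the four numbers $\frac12|\lambda_1\pm\lambda_2\pm\lambda_3|$. They are all of size $K$. Put $\gamma_k(s)=\prod_{i=1}^4\Gamma_\bC(s+w_i)$, where $\Gamma_\bC(s)=2(2\pi)^{-s}\Gamma(s)$. By \cite[\S1 and \S7]{CG}, for $F\in H_k$ the function $L(s,F;\spin)$ is a product of Godement--Jacquet $L$-functions, and
\begin{equation}\label{FE}
\Lambda(s,F)=\gamma_k(s)L(s,F;\spin)=\Lambda(1-s,F).
\end{equation}
It is also shown there that $\Lambda(s,F)$ has poles only when $F$ is of type $G_2$. In that case $\zeta(s)$ is one of the factors and some $w_i$ is zero. So $\Lambda(s,F)$ is entire for our weights.

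\subsection{The Standard L-function}
The factorization of the degree 7 standard $L$-function lets us compare $\cA_k$ with $H_k$.

\begin{lemma}\label{endo}
We have $|\cA_k\setminus H_k|\ll K^3$. For $\pi\in\cA_k\setminus H_k$ there are elliptic eigenforms $f,g,h$ of level one with $L(s,\pi;\spin)=L(s,f\times g)L(s,f\times h)$. This function is entire and satisfies \eqref{FE}.
\end{lemma}

\begin{proof}
Each $\pi\in\cA_k$ comes from a cuspidal representation of $G(\bA)$ of level one. Its standard parameter \cite{Ar} has infinitesimal character $\{0,\pm\lambda_1,\pm\lambda_2,\pm\lambda_3\}$. No two of these integers are consecutive. Hence the parameter is a sum of distinct orthogonal cuspidal representations of level one, exactly one of which has odd dimension. A summand of dimension $2m$ has central character $\mathrm{sgn}^m$ at infinity, so $m$ is even. The dimensions are therefore $7$ or $3+4$.

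In the first case the component group is trivial. By \cite[Theorem 1.1]{Xu}, every member of the global packet of $\pi$ is then automorphic. Replacing the archimedean component by the holomorphic discrete series shows that $\pi\in H_k$.

In the second case the parameter is $\mathrm{Sym}^2f\boxplus(g\boxtimes h)$, by \cite[Chapter 4]{CR}. Here $f,g,h$ have level one and weights $\lambda_a+1$, $\lambda_b+\lambda_c+1$, $|\lambda_b-\lambda_c|+1$, with $\{a,b,c\}=\{1,2,3\}$. There are $O(K^3)$ such triples. By Arthur's multiplicity formula, each accounts for at most one copy in $V_k$ of each of the eight discrete series. This gives the count.

By \cite[Theorem 1.2]{Xu}, the packet of $\pi$ is the endoscopic transfer of that of $(f,g,h)$, up to a quadratic twist. The twist is unramified at every prime, hence trivial. This gives the factorization. The last assertion is classical, since the weight of $f$ differs from those of $g$ and $h$.
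\end{proof}

Only the count is needed for Theorem \ref{main}.

\subsection{Combinatorial Relations}
The irreducible characters $\chi_\nu$ of $\mathrm{Spin}_7$ are indexed by $\nu_1\ge\nu_2\ge\nu_3\ge0$, all in $\bZ$ or all in $\bZ+\frac12$. For a family $\bn=(\nu_p)_p$ with almost all $\nu_p=0$, put
\[
\chi_\bn=\prod_p\chi_{\nu_p}(\theta_p),\qquad h_j(\bn)=\prod_pp^{\nu_{p,1}+\dots+\nu_{p,j}}\quad(j=1,2,3).
\]
Let $T_\bn$ be the Hecke operator with Satake transform $\chi_\bn$. It is self-adjoint, so $\chi_\bn(\pi)$ is real. The trivial bound for Satake parameters of unitary representations gives $\|T_\bn\|\le h_1(\bn)^{O(1)}$.

A \emph{Hecke polynomial of length at most $Y$} is a linear combination of the $\chi_\bn$ with $h_1(\bn)^2\le Y$. There are $Y^{O(1)}$ such $\bn$, and they satisfy $h_j(\bn)\le Y^{j/2}$. Length is submultiplicative.

We can evaluate a Hecke polynomial $Q$ at $\pi\in\cA_k$. We can also evaluate it at independent Haar-random elements $\theta_p$ of the compact group $\mathrm{Spin}(7)$. In this random model we write $\bE Q$ for the mean and $\|Q\|_q$ for the $L^q$ norm. The $\chi_\bn$ are then orthonormal. The power sum $c_m(p)=\operatorname{tr}\spin(\theta_p)^m$ has length at most $p^m$. Since the spin representation is irreducible and orthogonal,
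\begin{equation}\label{cm}
\bE c_1(p)=0,\qquad\bE c_2(p)=1,\qquad|\bE c_m(p)|\le8.
\end{equation}

Let $\chi(n)$ be the multiplicative function with $\chi(p^m)=\chi_{(m/2,m/2,m/2)}(\theta_p)$. The $\chi(n)$ are orthonormal, and $\chi(n)$ has length $n$. The following identity underlies the integral of \cite{BG}.

\begin{lemma}\label{zeta2}
We have $\sum_{m\ge0}\chi(p^m)x^m=(1-x^2)\det(1-\spin(\theta_p)x)^{-1}$. Consequently $L(s,\cdot\,;\spin)=\zeta(2s)\sum_n\chi(n)n^{-s}$.
\end{lemma}

\begin{proof}
The coefficient of $x^m$ on the right is the character of the harmonic polynomials of degree $m$ in eight variables. This space contains the representation of highest weight $(\frac m2,\frac m2,\frac m2)$. By Weyl's formula, both have dimension $(m+3)(m+5)!/(360\,m!)$.
\end{proof}

\section{The Petersson Formula}\label{s3}

Let $\cW=L^2(N(\bR)\backslash G_\infty,\psi)$, and let $\rho$ denote right translation. We use the following standard facts; see \cite[Chapter 15]{Wa2}. Exactly one discrete series of $G_\infty$ with infinitesimal character $\lambda$ is $\psi$-generic. Its Whittaker model is unique and square integrable. Let $\cW_k\subset\cW$ be the closure of this model, and let $\pr_k$ be the projection onto $\cW_k$.

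The map $u\mapsto W_u$ intertwines $V_\pi$ with $\cW_k$. By Schur's lemma, its composite with its adjoint is multiplication by $\omega_\pi$ on $\cW_k$. For smooth $f\in\cW$ of compact support modulo $N(\bR)$, define the Poincar\'e series
\[
P_f(g)=\sum_{\gamma\in N(\bZ)\backslash\Gamma}f(\gamma g).
\]
Unfolding gives $\langle u,P_f\rangle=\langle W_u,f\rangle$. Hence the projection of $P_f$ to $V_\pi$ satisfies
\begin{equation}\label{proj}
\|\pr_\pi P_f\|^2=\omega_\pi\|\pr_kf\|^2.
\end{equation}

Put $a=\mathrm{diag}(K^{5/2},K^{3/2},K^{1/2},K^{-1/2},K^{-3/2},K^{-5/2})$. Every simple root takes the value $K$ at $a$. We first show that all Kloosterman terms vanish in a long range.

\begin{lemma}\label{orth}
Suppose that $f$ is supported in $N(\bR)aU$, where each element of $UU^{-1}$ is represented by a symplectic matrix whose off-diagonal entries have absolute value at most $r$. If
\begin{equation}\label{range}
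6r^jh_j(\bn)h_j(\bn')<K^{j(6-j)}\qquad(j=1,2,3),
\end{equation}
then $\langle T_\bn P_f,T_{\bn'}P_f\rangle=\delta_{\bn=\bn'}\|f\|^2$.
\end{lemma}

\begin{proof}
Identify $\Gamma\backslash G_\infty$ with $G(\bQ)\backslash G(\bA)/G(\hat\bZ)$, and extend $\psi$ to the unramified character of $N(\bQ)\backslash N(\bA)$. Let $p^\nu\in G(\bQ_p)$ be the class modulo scalars of $\mathrm{diag}(p^{\nu_1},p^{\nu_2},p^{\nu_3},p^{-\nu_3},p^{-\nu_2},p^{-\nu_1})$. Define $\phi_\nu$ on $N(\bQ_p)p^\nu G(\bZ_p)$ by $\phi_\nu(np^\nu\kappa)=\psi(n)\delta_B(p^\nu)^{1/2}$, and extend it by zero. Here $\delta_B$ is the modulus character of the Borel subgroup.

The $\phi_\nu$ are orthonormal on $N(\bQ_p)\backslash G(\bQ_p)$. The Casselman--Shalika formula says that $T_\nu\phi_0=\phi_\nu$; see \cite{CS,FGKV}. Thus $T_\bn P_f$ is the sum over $N(\bQ)\backslash G(\bQ)$ of the translates of $f\otimes\bigotimes_p\phi_{\nu_p}$.

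Unfold the inner product and split it into double cosets $N(\bQ)\gamma N(\bQ)$, where $\gamma$ normalizes the diagonal torus and has Weyl class $w$. A coset contributes zero unless $\psi(\gamma n\gamma^{-1})=\psi(n)$ on the adelic points of $N\cap\gamma^{-1}N\gamma$. For $w=1$ this forces $\gamma=1$, which gives the stated term.

Let $w\ne1$, and let $S$ be the set of simple roots $\alpha$ with $w\alpha>0$. The condition on $\psi$ shows that $wS$ consists of simple roots. If $w_S$ is the longest element generated by $S$, then $ww_S$ makes every simple root negative. So $w=-w_S$. Choose $j$ such that the $j$-th simple root is not in $S$. Then $\gamma$ maps the span of the first $j$ basis vectors to the span of the last $j$. Hence its lower left $j\times j$ minor $\Delta_j(\gamma)$ is non-zero.

The function $D_j=\Delta_j^2/\mathrm{sim}^j$, where $\mathrm{sim}$ is the similitude character, is well defined on $G$ and bi-invariant under $N$. If the coset contributes, then up to $N$ on both sides, $\gamma$ lies in $aUU^{-1}a^{-1}$ at infinity and in $p^{\nu_p}G(\bZ_p)p^{-\nu'_p}$ at each $p$. Therefore
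\[
|D_j(\gamma)|_\infty\le\left(6r^jK^{-j(6-j)}\right)^2,\qquad\prod_p|D_j(\gamma)|_p\le\left(h_j(\bn)h_j(\bn')\right)^2.
\]
Since $D_j(\gamma)\in\bQ^\times$, the product formula contradicts \eqref{range}.
\end{proof}

To apply this, we need to know where Whittaker functions are concentrated. Let $W\in\cW_k$ be a unit highest weight vector in the lowest $\mathrm U(3)$-type. Let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be the Cartan decomposition of the Lie algebra of $G_\infty$.

\begin{lemma}\label{conc}
We have $\|XW\|\ll K|X|$ for $X\in\mathfrak g$. There is a compact set $\cC\subset G_\infty$, depending only on $\Omega$, such that for each fixed $D\in U(\mathfrak g)$ and $B>0$, the $L^2$ norm of $DW$ outside $N(\bR)a\cC$ is $O(K^{-B})$.
\end{lemma}

\begin{proof}
Let $\mathfrak t\subset\mathfrak k$ be a Cartan subalgebra. The weight of $W$ is within $O(1)$ of a Weyl conjugate of $\lambda$. Write it as $iK\xi$, and extend $\xi$ by zero on the orthogonal complement of $\mathfrak t$. Then $\xi$ lies in a fixed compact set of regular elliptic elements of $\mathfrak g^*$. Put $\tilde X=X-iK\xi(X)$.

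Let $v\in\cW_k$ be a unit vector of weight $\mu$ in a $\mathrm U(3)$-type of highest weight $\tau$, where $\mu$ and $\tau$ are both $iK\xi+O(1)$. Sum $\|\tilde Xv\|^2$ over orthonormal bases of $\mathfrak t$, of $\mathfrak k\cap\mathfrak t^\perp$ and of $\mathfrak p$. By the Casimir eigenvalues, the three sums are
\[
O(1),\qquad|\tau|^2-|\mu|^2+O(K),\qquad|\tau|^2-|\lambda|^2+O(K).
\]
All three are $O(K)$. Applying an element of $\mathfrak g$ changes $\mu$ and $\tau$ by $O(1)$. This proves the first assertion, and by iteration
\begin{equation}\label{local}
\|\tilde X_1\cdots\tilde X_mDW\|\ll K^{m/2+\deg D}
\end{equation}
for fixed $m$ and $X_1,\dots,X_m$ in a fixed basis of $\mathfrak g$.

Write $g=nat\kappa$ in Iwasawa coordinates. For a positive root $\beta$ with standard root vector $E_\beta$, let $Z=\mathrm{Ad}(\kappa^{-1})E_\beta$. Left equivariance under $N(\bR)$ gives, for every smooth $v\in\cW$,
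\[
(\tilde Z^mv)(g)=(iKd_\beta)^mv(g),\qquad d_\beta=2\pi\beta(t)\,\delta_{\beta\text{ simple}}-\xi(Z).
\]
Fix a small $\delta>0$. Where some $|d_\beta|\ge\delta$, we get $|v(g)|\ll K^{-m}\sum|\tilde X_1\cdots\tilde X_mv(g)|$, summed over $m$-tuples of basis vectors. By \eqref{local}, the norm of $DW$ on this set is $O(K^{\deg D-m/2})$, and $m$ is arbitrary.

Now suppose that all $|d_\beta|<\delta$. Then $\alpha(t)\ll1$ for every simple root $\alpha$. If $\alpha(t)<\delta$ for some $\alpha$, then $\xi\circ\mathrm{Ad}(\kappa^{-1})$ has norm $O(\delta)$ on the nilradical of the maximal parabolic attached to $\alpha$. But a regular elliptic element lies in no proper parabolic subalgebra, so it is not orthogonal to such a nilradical. By compactness this is a contradiction for small $\delta$. Hence $t$ lies in a fixed compact set.
\end{proof}

We can now prove the Petersson formula for a single weight.

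\begin{lemma}\label{pet}
Fix $\delta,B>0$. If $h_j(\bn)h_j(\bn')\le K^{j(6-j)-\delta}$ for $j=1,2,3$, then
\begin{equation}\label{pet1}
\sum_{\pi\in\cA_k}\omega_\pi\chi_\bn(\pi)\chi_{\bn'}(\pi)=\delta_{\bn=\bn'}+O(K^{-B}).
\end{equation}
In particular, every Hecke polynomial $Q$ of length at most $K^{6-\delta}$ satisfies
\begin{equation}\label{pet2}
\sum_{\pi\in\cA_k}\omega_\pi Q(\pi)=\bE Q+O(K^{-B}\|Q\|_2).
\end{equation}
\end{lemma}

\begin{proof}
Let $z_1,z_2,z_3$ be the central elements of $U(\mathfrak g)$ whose eigenvalues $z_i(\lambda)$ are the elementary symmetric functions of $\lambda_1^2,\lambda_2^2,\lambda_3^2$. Put $f(nat\kappa)=b(t)W(nat\kappa)$, where $b$ is a fixed smooth compactly supported function equal to 1 on a large compact set. By Lemma \ref{conc}, for every $B$,
\[
\|f-W\|\ll K^{-B},\qquad\|(z_i-z_i(\lambda))f\|\ll K^{-B}.
\]
Lemma \ref{orth}, with $r\asymp1$ and $\bn=\bn'=0$, then gives $\|(z_i-z_i(\lambda))P_f\|\ll K^{-B}$.

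Let $\sigma$ be an irreducible unitary representation on which each $z_i$ acts by a scalar within 1 of $z_i(\lambda)$. Since $\lambda/K$ is uniformly regular, $\sigma$ has infinitesimal character $\lambda+O(1/K)$. We claim that $\sigma$ is a discrete series. Otherwise, by the Langlands classification \cite{Kn}, it is a subquotient of a representation induced from a twisted discrete series of a Levi subgroup with a factor $\mathrm{GL}_1$ or $\mathrm{GL}_2$. The twist has bounded real part because $\sigma$ has bounded matrix coefficients. So either some $\lambda_i$ or some $\lambda_i\pm\lambda_j$ with $i\ne j$ is $O(1)$, which is false. This proves the claim. By integrality, the infinitesimal character of $\sigma$ is exactly $\lambda$.

Decomposing $L^2(\Gamma\backslash G_\infty)$ as a direct integral, we conclude that $P_f$ is within $O(K^{-B})$ of its projection to $V_k$. Now \eqref{pet1} follows from Lemma \ref{orth}, from \eqref{proj} and from the polynomial bound on $\|T_\bn\|$. Taking $\bn'=0$ and summing gives \eqref{pet2}.
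\end{proof}

Lemma \ref{pet} controls mean squares only up to length about $K^3$. An average over the weight raises this to $K^4$. For a function $Q$ on the sets $\cA_k$, write
\[
\|Q\|_{q,K}=\Big(K^{-3}\sum_{k\in K\Omega}\sum_{\pi\in\cA_k}\omega_\pi|Q(\pi)|^q\Big)^{1/q}.
\]

\begin{lemma}\label{sieve}
If $Q$ has length at most $Y$, then $\|Q\|_{2,K}\ll(1+Y/K^4)^6\|Q\|_2$.
\end{lemma}

\begin{proof}
Let $r=c\min(K^{-1},K^3/Y)$, with $c>0$ small. Choose a smooth $\varphi\ge0$ on $G_\infty$ with integral 1, supported within distance $r$ of the identity, and with $\varphi\ll r^{-21}$. Fix a compact neighbourhood $U_1$ of the identity, and let $\mathcal D=N(\bR)\backslash N(\bR)a\cC U_1^{-1}$. For $x\in a\cC U_1^{-1}$ put
\[
f_x(g)=\int_{N(\bR)}\varphi(x^{-1}ng)\overline{\psi(n)}\,dn,\qquad\text{so that}\quad\langle v,f_x\rangle=(\rho(\varphi)v)(x).
\]
Lemma \ref{orth} applies to $f_x$ with $O(r)$ in place of $r$. Condition \eqref{range} holds for all $\bn,\bn'$ occurring in $Q$, because $rY\le cK^3$. Bessel's inequality and \eqref{proj} give
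\begin{equation}\label{bessel}
\sum_{k\in K\Omega}\|\pr_kf_x\|^2\sum_{\pi\in\cA_k}\omega_\pi|Q(\pi)|^2\le\|Q\|_2^2\,\|f_x\|^2.
\end{equation}

We integrate this over $x\in\mathcal D$. The set of $n\in N(\bR)$ with $x^{-1}nx=1+O(r)$ has measure $O(r^9\delta_B(a))$. Hence $\|f_x\|^2\ll r^{-12}\delta_B(a)$. Since $\mathcal D$ has measure $O(\delta_B(a)^{-1})$, the right side integrates to $O(r^{-12}\|Q\|_2^2)$.

The formal degree of $\cW_k$ is of size $K^9$. So Schur orthogonality gives
\[
\|\pr_kf_x\|^2\gg K^9\int_{U_1}|(\rho(\varphi)\rho(g)W)(x)|^2\,dg.
\]
For $g\in U_1$, Lemma \ref{conc} shows that $\rho(g)W$ has norm $1-o(1)$ on $\mathcal D$. It also shows that $\|\rho(\varphi)\rho(g)W-\rho(g)W\|\ll rK\le c$. Thus $\int_{\mathcal D}\|\pr_kf_x\|^2dx\gg K^9$ when $c$ is small. Inserting this in \eqref{bessel} gives $\|Q\|_{2,K}^2\ll(rK)^{-12}\|Q\|_2^2$.
\end{proof}

Finally, we show that the elements of $\cA_k\setminus H_k$ are negligible.

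\begin{lemma}\label{small}
For each $\epsilon>0$, the $\pi\in\cA_k$ with $\omega_\pi>K^{-7/2+\epsilon}$ have total harmonic weight $O((\log K)^{-2})$. The same bound holds for $\cA_k\setminus H_k$, and \eqref{mass} holds.
\end{lemma}

\begin{proof}
Let $z=(\log K)^A$, with $A\ge3$ fixed and large. Call $\pi$ \emph{typical} if, for both $\nu=(1,0,0)$ and $\nu=(\frac12,\frac12,\frac12)$, the average over $p\le z$ of $\chi_\nu(\theta_p)^2$ is at least $\frac12$ and that of $\chi_\nu(\theta_p)^4$ is at most 65. In the random model these averages have mean 1 and mean at most 64, and their variances are $O(\log z/z)$. By \eqref{pet2} and Chebyshev's inequality, the atypical $\pi$ have total weight $O((\log K)^{-2})$.

Let $\pi$ be typical. By Cauchy--Schwarz, there are disjoint sets $\mathcal P_1,\mathcal P_2$, each of $\gg z/\log z$ primes up to $z$, on which the first and the second character respectively have absolute value at least $\frac12$. Put
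\[
m_1=\Big\lfloor\Big(\frac32-\frac1A\Big)\frac{\log K}{\log z}\Big\rfloor,\qquad m_2=\Big\lfloor\frac{2\log K}{\log z}\Big\rfloor.
\]
Consider all $\bn$ equal to $(1,0,0)$ at $m_1$ primes of $\mathcal P_1$, to $(\frac12,\frac12,\frac12)$ at $m_2$ primes of $\mathcal P_2$, and to zero elsewhere. They satisfy $h_j(\bn)^2\le K^{3+2j-2/A}$, so \eqref{pet1} applies to each pair. Moreover,
\[
S=\sum_\bn\chi_\bn(\pi)^2\ge\prod_{i=1,2}\Big(\frac{|\mathcal P_i|}{4m_i}\Big)^{m_i}\ge K^{7/2-O(1/A)}.
\]
Apply \eqref{pet1} to the square of $\sum_\bn\chi_\bn(\pi)\chi_\bn$ and keep only the term $\pi$. This gives $\omega_\pi S^2\le2S$, which proves the first assertion. The second follows from Lemma \ref{endo}. Then \eqref{mass} follows from \eqref{pet2} with $Q=1$.
\end{proof}

\section{Proof of Main Theorems}\label{s4}

\subsection{Proof of Theorem 1.1}
We need a polynomial that usually behaves like $e^{-x}$ but has a much smaller fourth moment.

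\begin{lemma}\label{poly}
Fix $C>0$. For each large integer $j$ there is a real polynomial $q_j$ of degree at most $j^4$ with the following property. If $P$ is a real random variable with $\bE e^{tP}\le e^{Cjt^2}$ for all real $t$, then
\[
\|e^Pq_j(P)-1\|_4\ll e^{-c\sqrt j},\qquad\|q_j(P)\|_4\ll e^{j^{3/4}}.
\]
Here $c>0$ and the implied constants depend only on $C$.
\end{lemma}

\begin{proof}
Let $h=j^{3/4}$, and let $\Theta$ be the convolution of the indicator function of $[-h,h]$ with the standard Gaussian density. Then $0\le\Theta\le1$ and $e^{-x}\Theta(x)\le e^{h+1/2}$. For $|x|\le h/2$ we have $1-\Theta(x)\le2e^{-h^2/8}$. The event $|P|>h/2$ has probability at most $2e^{-\sqrt j/(16C)}$. So both bounds hold with $e^{-x}\Theta(x)$ in place of $q_j(x)$.

We truncate the Fourier integral of $\Theta$ and the exponential series, and set
\[
q_j(x)=\int_{-j}^j\frac{\sin ht}{\pi t}e^{-t^2/2}\sum_{0\le m\le j^4}\frac{((it-1)x)^m}{m!}\,dt.
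\]
We have $\|e^{\pm P}\|_8\le e^{8Cj}$ and $\|P\|_{8m}\ll\sqrt{mj}$. Hence
\[
\|q_j(P)-e^{-P}\Theta(P)\|_8\ll je^{-j^2/2+8Cj}+j\sum_{m>j^4}\Big(\frac{O(j^{3/2})}{\sqrt m}\Big)^m\ll e^{-j^2/3}.
\]
The lemma follows from H\"older's inequality.
\end{proof}

\emph{The mollifier.} Put $X=K^4$, $\ell=\log X$ and $\ell_j=\ell e^{-j^2}$. Let $J$ be a large absolute constant, and let $R$ be the largest integer with $\ell_R\ge e^R$. Then $R^2\sim\log\ell$ and $\ell_R=e^{O(R)}$. Define sets of primes
\[
I_j=\{e^{\ell_{j+1}}<p\le e^{\ell_j}\}\quad(J\le j<R),\qquad I_R=\{p\le e^{\ell_R}\}.
\]
The sums $v_j=\sum_{p\in I_j}1/p$ satisfy $v_j=2j+O(1)$ for $j<R$, and $v_R\ll R$. Put
\[
P_j=\sum_{p\in I_j}\Big(\frac{c_1(p)}{\sqrt p}+\frac{c_2(p)-1}{2p}\Big),\qquad M_j=e^{v_j/2}q_j(P_j),\qquad M=\prod_{j=J}^RM_j.
\]
By \eqref{cm} and Hoeffding's lemma, Lemma \ref{poly} applies to $P_j$ with an absolute constant $C$.

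We write $M_{<i}$ and $M_{\ge i}$ for the partial products. The length of $M_j$ is at most $\exp(2j^4\ell_j)$. So $M_{\ge i}$ has length at most $e^{T_i}$, where $T_i=i^5\ell_i\le\ell/10$. By independence,
\begin{equation}\label{M4}
\|M_{<i}\|_4\le\exp\left(\tfrac12i^2+O(i^{7/4})\right),\qquad\|M\|_4\le\ell^{1/2+o(1)}.
\end{equation}

In the random model let $Z_j(s)=\prod_{p\in I_j}\sum_m\chi(p^m)p^{-ms}$ and $Z_{\ge i}=\prod_{j\ge i}Z_j$. Lemma \ref{zeta2} gives
\[
\log Z_j(\tfrac12)=P_j-\frac{v_j}2+O\Big(\sum_{p\in I_j}p^{-3/2}\Big).
\]
These errors are real and summable over $j$, and so are the bounds $e^{-c\sqrt j}$ in Lemma \ref{poly}. By independence, for large $J$ we obtain
\begin{equation}\label{centre}
\bE\left[Z_{\ge J}(\tfrac12)M\right]\ge c_0,\qquad\|Z_{\ge i}(\tfrac12)M_{\ge i}\|_4\ll1,
\end{equation}
where $c_0>0$ and the implied constant are independent of $J$.

Let $|\Re z|\le1/\ell_i$ and $p\le e^{\ell_i}$. The logarithm of the factor at $p$ of $Z_{\ge i}(\frac12+z)/Z_{\ge i}(\frac12)$ is
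\[
\frac{c_1(p)(p^{-z}-1)}{\sqrt p}+O\Big(\frac{|p^{-z}-1|}p\Big).
\]
The first term has mean zero, so this factor has $L^4$ norm at most $\exp(O(\min(1,|z|\log p)/p))$. Mertens' estimates, H\"older's inequality and \eqref{centre} now give
\begin{equation}\label{shift}
\|Z_{\ge i}(\tfrac12+z)M_{\ge i}\|_2\ll(1+|z|\ell_i)^{O(1)},
\end{equation}
again with constants independent of $J$.

\emph{The first moment.} Fix a smooth function $\eta$ with $\eta=0$ on $(-\infty,1]$ and $\eta=1$ on $[2,\infty)$. For $d=0,1$ put
\[
A^{(d)}=\sum_n\frac{\chi(n)}{\sqrt n}\Big(\log\frac Xn\Big)^d\eta\Big(\frac{\log(X/n)}{T_R}\Big).
\]
We shall see that $A^{(1)}$ approximates the central value. Let
\[
\mathfrak m(z)=\bE\left[Z_{\ge J}(\tfrac12+z)M\right]=\sum_n\bE[\chi(n)M]\,n^{-1/2-z}.
\]
Only $n\le e^{T_J}$ contribute, and for these $n$ the factor $\eta$ equals 1. Hence $\bE[A^{(1)}M]=\ell\,\mathfrak m(0)+\mathfrak m'(0)$. By \eqref{shift} and Cauchy's estimate, $\mathfrak m'(0)\ll\ell e^{-J^2}$. We now fix $J$ so large that $|\mathfrak m'(0)|\le c_0\ell/3$.

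The polynomial $A^{(1)}M$ has length at most $K^5$ and norm $K^{O(1)}$. Thus \eqref{pet2} and \eqref{centre} give
\begin{equation}\label{first}
\sum_{\pi\in\cA_k}\omega_\pi A^{(1)}(\pi)M(\pi)\ge\frac{c_0\ell}2\qquad\text{for every }k\in K\Omega.
\end{equation}

\emph{The moment of order $4/3$.} We claim that
\begin{equation}\label{upper}
\|A^{(1)}M\|_{4/3,K}\ll\ell,\qquad\|A^{(0)}M\|_{4/3,K}\le\ell^{1/2+o(1)}.
\end{equation}
Fix $d$ and set $T_{J-1}=\ell$. Then $A^{(d)}=\sum_{j=J}^RA_j$, where
\[
A_j=\sum_n\frac{\chi(n)}{\sqrt n}g_j\Big(\log\frac Xn\Big),\qquad g_j(u)=u^d\left(\eta(u/T_j)-\eta(u/T_{j-1})\right).
\]
Fix $j$ and write $U=T_{j-1}$. The function $g_j$ is supported in $[T_j,2U]$. So $A_jM_{\ge j}$ has length at most $X$.

We estimate its norm in the random model. Write $n=bm$, where the prime factors of $b$ exceed $e^{\ell_j}$ and those of $m$ do not. The $\chi(b)$ are orthonormal and independent of the small primes. Hence
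\[
\|A_jM_{\ge j}\|_2^2=\sum_{b\le X}\frac1b\left\|\mathcal G(\log(X/b))M_{\ge j}\right\|_2^2,\qquad\mathcal G(x)=\sum_m\frac{\chi(m)}{\sqrt m}g_j(x-\log m).
\]
With $z=-1/U+it$, Fourier inversion gives $g_j(u)=\int\tilde g(t)e^{zu}dt$. Integration by parts shows that $\tilde g(t)\ll_BU^{1+d}(1+|t|T_j)^{-B}$. Thus
\[
\mathcal G(x)=\int\tilde g(t)e^{zx}Z_{\ge j}(\tfrac12+z)\,dt.
\]
Since $\ell_j\le T_j\le U$, the bound \eqref{shift} yields $\|\mathcal G(x)M_{\ge j}\|_2\ll U^{1+d}\ell_j^{-1}e^{-x/U}$.

By the upper bound sieve, there are $O(y/\ell_j)$ values of $b$ in $(1,y]$. Therefore $\sum_{b\le X}b^{-1}(b/X)^{2/U}\ll U/\ell_j$, and
\begin{equation}\label{piece}
\|A_jM_{\ge j}\|_2\ll U^d(U/\ell_j)^{3/2}\ll\big(\ell e^{-j^2}\big)^de^{O(j)}.
\end{equation}
The last constant may depend on $J$, which is now fixed.

Both $A_jM_{\ge j}$ and $M_{<j}^2$ have length at most $K^4$. By H\"older's inequality, Lemma \ref{sieve}, \eqref{M4} and \eqref{piece},
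\[
\|A_jM\|_{4/3,K}\le\|A_jM_{\ge j}\|_{2,K}\|M_{<j}\|_{4,K}\ll\ell^d\exp\left(\left(\tfrac12-d\right)j^2+O(j^{7/4})\right).
\]
Summing over $J\le j\le R$ proves \eqref{upper}. Lemma \ref{sieve} applied to $M^2$ also gives
\begin{equation}\label{MK}
\|M\|_{4,K}\le\ell^{1/2+o(1)}.
\end{equation}

\emph{The central value.} Let $F\in H_k$. By \eqref{FE}, Lemma \ref{zeta2} and the usual contour shift,
\[
L(\tfrac12,F;\spin)=\sum_n\frac{\chi(n)}{\sqrt n}\mathcal V_k(n),\qquad\mathcal V_k(y)=\frac1{\pi i}\int_{(10)}\frac{\gamma_k(\frac12+s)}{\gamma_k(\frac12)}\zeta(1+2s)e^{s^2}y^{-s}\frac{ds}s,
\]
with $\chi(n)$ evaluated at $F$. The ratio of gamma factors is $O(X^{\Re s})$ for bounded $\Re s$. Put $u=\log(X/y)$. Then $\mathcal V_k(y)\ll e^{10u}$. Moving the contour to $\Re s=-1$, past a double pole at 0, gives
\[
\mathcal V_k(y)=u+\kappa_k+O(e^{-u}),\qquad\kappa_k\ll1.
\]
Both estimates may be differentiated in $u$. Hence $E_k(y)=\mathcal V_k(y)-(u+\kappa_k)\eta(u/T_R)$ satisfies
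\[
|E_k(y)|+|yE_k'(y)|\ll\beta(u):=\begin{cases}e^{-u},&u\ge2T_R,\\T_R,&0\le u<2T_R,\\e^{10u},&u<0.\end{cases}
\]

To remove the dependence on $k$, let $S_m(y)=\sum_{e^m\le n<y}\chi(n)n^{-1/2}$ for $m\ge0$ and $y\le e^{m+1}$. Let $\beta_m$ be the supremum of $\beta(u)$ over $e^m\le y\le e^{m+1}$. Partial summation gives
\begin{equation}\label{afe}
|L(\tfrac12,F;\spin)-A^{(1)}(F)|\ll|A^{(0)}(F)|+\cE(F),
\end{equation}
where
\[
\cE=\sum_{m\ge0}\beta_m\Big(|S_m(e^{m+1})|+\int_{e^m}^{e^{m+1}}|S_m(y)|\frac{dy}y\Big).
\]
Since $\|S_m(y)\|_2\ll1$, Lemma \ref{sieve} gives
\begin{equation}\label{err}
\|\cE\|_{2,K}\ll\sum_m\beta_m(1+e^m/X)^6\ll T_R^2=\ell^{o(1)}.
\end{equation}

\emph{Conclusion.} Choose $\Omega$ so that $K\Omega$ contains all but $\frac12\epsilon K^3$ of the weights with $k_1\le K$. Put $\cE'=(|A^{(0)}|+\cE)|M|$. By \eqref{upper}, \eqref{MK} and \eqref{err}, we have $\|\cE'\|_{4/3,K}\le\ell^{1/2+o(1)}$. By Markov's inequality there is $C_\epsilon$ such that all but $\frac12\epsilon K^3$ weights $k\in K\Omega$ satisfy
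\begin{equation}\label{good}
\sum_{\pi\in\cA_k}\omega_\pi\left(\Big|\frac{A^{(1)}M}\ell\Big|^{4/3}+\Big|\frac{\cE'}{\ell^{2/3}}\Big|^{4/3}+\Big|\frac M{\ell^{1/2+\epsilon/4}}\Big|^4\right)\le C_\epsilon.
\end{equation}

Fix such a $k$. Let $\mu$ be the total harmonic weight of the $\pi\in\cA_k$ with $|A^{(1)}M|\ge c_0\ell/4$. By \eqref{first}, \eqref{good} and H\"older's inequality,
\[
\frac{c_0}2\le\frac{c_0}4+o(1)+C_\epsilon^{3/4}\mu^{1/4}.
\]
So $\mu\gg_\epsilon1$. From these $\pi$ remove those outside $H_k$, those with $\cE'>\ell^{3/4}$, and those with $|M|>\ell^{1/2+\epsilon/2}$. By Lemma \ref{small} and \eqref{good}, the weight removed is $o(1)$.

For every remaining $F$, \eqref{afe} gives $|L(\frac12,F;\spin)M(F)|\gg\ell$. Hence $|L(\frac12,F;\spin)|\gg\ell^{1/2-\epsilon/2}$. This proves \eqref{mainineq}, and \eqref{mass} was proved in Lemma \ref{small}. \qed

\subsection{Proof of Theorem 1.2}
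By \eqref{FE} and Lemma \ref{endo}, the explicit formula (see \cite{ILS}) applies to every $\pi\in\cA_k$. With Stirling's formula it reads
\[
D(\pi;\Phi)=\hat\Phi(0)-\frac2{\log K^8}\sum_{m\ge1}\sum_pc_m(p)\frac{\log p}{p^{m/2}}\hat\Phi\Big(\frac{m\log p}{\log K^8}\Big)+O\Big(\frac1{\log K}\Big).
\]
The support condition restricts the sum to $p^m\le K^{6-\delta}$ for some $\delta>0$. So after summing against $\omega_\pi$, we may use \eqref{pet2} to replace $c_m(p)$ by its mean \eqref{cm}. The terms with $m=1$ vanish. Those with $m=2$ give $-\frac12\Phi(0)+o(1)$, by the Prime Number Theorem. Those with $m\ge3$ give $O(1/\log K)$.

On GRH, the standard count of zeros gives $D(\pi;\Phi)\ll\log K$. By Lemma \ref{small}, the elements of $\cA_k\setminus H_k$ therefore contribute $O(1/\log K)$. This proves the first equality in the theorem. The second is Plancherel's formula. \qed

\section{Application to Non-vanishing of Central Values}\label{s5}

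\subsection{Proof of Corollary 1.1}
By Lemma \ref{small}, the forms with $\omega_F\le K^{-7/2+\epsilon/2}$ contribute at least $c(\epsilon)/2$ to \eqref{mainineq}. This gives the count. Lemma \ref{sieve} gives
\[
\|A^{(d)}\|_{2,K}^2\ll\sum_{n\le X}\frac{\ell^{2d}}n\ll\ell^{2d+1},
\]
and the second moment bound follows from \eqref{afe} and \eqref{err}. \qed

\subsection{Proof of Corollary 1.2}
We argue as in \cite{ILS,Zh}. By \eqref{FE}, a central zero has even order. So if $\Phi\ge0$ and $\Phi(0)=1$, Theorem \ref{density} bounds the harmonic weight of the vanishing forms by $\frac12\hat\Phi(0)-\frac14+o(1)$. Take non-negative Schwartz approximations to $(\sin\pi vx/\pi vx)^2$, and let $v$ increase to $\frac34$. The bound tends to $\frac23-\frac14=\frac5{12}$. Now use \eqref{mass}. \qed

\subsection{Further Discussion}
Our results have three limitations. First, the positive proportion is harmonic, and we have not computed $c(\epsilon)$. The set $H_k$ has size about $K^9$, so Corollary \ref{count} is far from a positive natural density.

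Second, Lemma \ref{conc} needs $\lambda/K$ to stay away from the walls of the Weyl chamber. Scalar weights lie within a bounded distance of the walls and are not covered. For the same reason, the method does not settle the question raised in \cite{Zh} about standard $L$-functions of scalar-valued forms of degree 2.

Third, the method for spinor $L$-functions stops at degree 3. In degree $n$, the exponent $j(6-j)$ in Lemma \ref{orth} becomes $j(2n-j)$. The large sieve then reaches length $K^{n+1}$, while the square root of the spinor conductor is $K^{2^{n-1}}$. These agree for $n=3$. For $n\ge4$ one would need cancellation in the Kloosterman terms.

\end{document}
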